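\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,mathtools,geometry}
\DeclarePairedDelimiter{\ceil}{\lceil}{\rceil}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\sP}{\mathsf P}
\newcommand{\cR}{\mathcal R}
\newcommand{\ev}{\operatorname{ev}}

\begin{document}
\title[Sharp Instability of Nikodym Bounds]{On the Sharp Instability of Nikodym Maximal Function Bounds over Riemannian Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the Riemannian metrics that can be perturbed in $C^\infty$ so that the universal $L^{\frac{d+1}2}\to L^{d+1}$ bound for the Nikodym maximal function becomes best possible. This replaces the totally geodesic hypothesis of Sogge, Xi and Xu by a necessary and sufficient condition, and lowers their exponent in even dimensions. In dimension three we find the critical exponent of every smooth metric of nonconstant curvature. It equals $2+\frac1{2m-3}$, where $m\in[3,\infty]$ is an invariant of the Jacobi equation, generically the contact order. We also show that Nikodym-type sets in a generic three-manifold have Hausdorff dimension at least $\frac73$.
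\end{abstract}
\maketitle

\section{Introduction}

The Nikodym problem asks how small a subset of $\R^d$ can be if, through every point of a set of positive measure, there passes a line meeting it in positive length. Its quantitative form concerns averages over thin tubes. It makes sense on a manifold once lines are replaced by geodesics. Throughout, $(M^d,g)$ is smooth, closed and connected, $d\ge3$, and $n=d-1$.

\begin{definition}
For small $\beta>0$, let $f^{**}_\delta(x)$ be the supremum of the averages of $|f|$ over the $\delta$-neighborhoods of geodesic segments of length $\beta$ through $x$. The critical exponent $p(g)$ is the supremum of those $p\le d$ such that, for some $\beta$ and all $\eps>0$,
\begin{equation}\label{N}
\|f^{**}_\delta\|_{L^q(M)}\le C_\eps\delta^{1-\frac dp-\eps}\|f\|_{L^p(M)},\qquad q=(d-1)p'.
\end{equation}
\end{definition}

In Euclidean space the maximal Nikodym conjecture asserts \eqref{N} for $p=d$. Wolff \cite{Wolff} reached $p=\frac{d+2}2$, and Sogge \cite{Sogge} and Xi \cite{Xi} did the same in constant curvature. For variable curvature one has the following.

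\begin{theorem}[Minicozzi and Sogge \cite{MS}]\label{MS}
Every metric satisfies $p(g)\ge\frac{d+1}2$.
\end{theorem}

\begin{theorem}[Sogge, Xi and Xu \cite{SXX}]\label{SXX}
If $(M^d,g)$ has a local totally geodesic submanifold of dimension $\ceil{\frac{d+1}2}$, then there are arbitrarily small perturbations $g'$ of $g$ with $p(g')\le\ceil{\frac{d+1}2}$.
\end{theorem}

Later work has been organized around two conditions. Failure of Bourgain's condition rules out the full conjectured range \cite{B2,GWZ,GGNSZ}, and for analytic metrics this condition means constant curvature \cite{DGGZ}. In the other direction, finite contact order forces Nikodym-type sets to have dimension above $\frac{d+1}2$ when $d$ is odd \cite{DGGZ,GLX}. For analytic three-manifolds of contact order $\omega$ the known lower bound is $2+\frac1{2\omega-1}$, which gives $2+\frac1{11}$ for generic local metrics \cite{GLX,DGG}. Sogge \cite{Sogge} had obtained Minkowski dimension $\frac73$ under his chaotic curvature condition, and left the optimal maximal estimates open. Dai, Gong and Guo \cite{DGG} showed that his condition never holds along all geodesics.

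We first find the exact hypothesis for Theorem \ref{SXX}. Along a unit speed geodesic, write the normal Jacobi equation in a parallel orthonormal frame as $J''+R(t)J=0$, with $R(t)$ a symmetric $n\times n$ matrix. The following is the infinite order version of a notion of Lytchak and Petrunin \cite{LP}.

\begin{definition}
The metric $g$ is exceptional if, for some geodesic, the matrices $R(0),R'(0),R''(0),\dots$ have a common invariant subspace $K$ with $0<\dim K<n$.
\end{definition}

\begin{theorem}\label{main}
Let $d\ge3$.
\begin{enumerate}
\item[(i)] If $g$ is exceptional, it is a $C^\infty$ limit of metrics $g'$ with $p(g')=\frac{d+1}2$.
\item[(ii)] If $g$ is not exceptional, there is $c>0$ such that $p(g')\ge\frac{d+1}2+c$ for all $g'$ in a $C^\infty$ neighborhood of $g$.
\end{enumerate}
\end{theorem}

A local totally geodesic submanifold of any dimension from $2$ to $d-1$ makes $g$ exceptional. The ceiling in Theorem \ref{SXX} has also disappeared, so Theorem \ref{MS} is sharp in even dimensions too. Here the choice $q=(d-1)p'$ matters. The examples of \cite{SXX} work for every $q$, and we make no such claim for ours.

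In dimension three we can compute $p(g)$ itself.

\begin{definition}\label{defm}
Let $d=3$. Let $m(g)\in[2,\infty]$ be the infimum of the numbers $m\ge2$ for which there are $\beta_0,C>0$ with the following property. If $J_1,J_2$ are normal Jacobi fields along a geodesic $\gamma:[0,\beta_0]\to M$, and $|J_1|,|J_2|\le r$ on a subinterval $I$ of length $r$, then
\begin{equation}\label{H}
\sup_{[0,\beta_0]}|J_1\wedge J_2|\le C\kappa^{\frac1{m-1}},\qquad\text{where }\kappa=r^{-2}\sup_I|J_1\wedge J_2|.
\end{equation}
\end{definition}

\begin{theorem}\label{three}
If $(M^3,g)$ does not have constant curvature, then $m(g)\ge3$ and
\[p(g)=2+\frac1{2m(g)-3}.\]
If $g$ is not exceptional, then $m(g)$ is the contact order $\omega=3+\max\operatorname{ord}_{t=0}R_{12}(t)$, the maximum being over all geodesics and parallel orthonormal frames.
\end{theorem}

Thus $p(g)\le\frac73$ as soon as the curvature is not constant. We shall see that $S^2\times S^1$ attains this value. In constant curvature, $p(g)=3$ follows from the Kakeya maximal theorem in the recent preprint \cite{OAI}, together with \cite{Tao} and the straightening of geodesics \cite{GaoLX}. We do not use that result.

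\begin{theorem}\label{generic}
Let $k=\lfloor n/2\rfloor$. On an open dense set of metrics,
\[\frac{d+1}2<p(g)\le1+\frac{3kn}{7k-n}.\]
The right side is $\frac{3d+2}5$ when $d$ is odd. For $d=3$ the set can be chosen so that $p(g)\in\{\frac{31}{15},\frac{27}{13},\frac{23}{11},\frac{19}9,\frac{15}7\}$.
\end{theorem}

\begin{corollary}\label{dim}
Let $(M^3,g)$ be nonexceptional, as a generic metric is, and let $\beta$ be small. Suppose that through each point of a set of positive measure there is a geodesic segment of length $\beta$ meeting $\mathcal N$ in positive length. Then $\mathcal N$ has Hausdorff dimension at least $\frac73$.
\end{corollary}

For nonexceptional metrics with $d\ge4$ we do not determine $p(g)$, and the constant $c$ in Theorem \ref{main} is not explicit.

The exponent in Theorem \ref{three} has a simple explanation. Suppose that a two-parameter family of geodesics stays within $\delta=r^m$ of a surface while crossing a ball of radius $r$, and later fills a set of measure $r$. Testing \eqref{N} on this slab gives $r^{1+1/q}\lesssim\delta^{1-3/p}(r^2\delta)^{1/p}$, that is, $p\le2+\frac1{2m-3}$. Focusing examples of this kind go back to \cite{B2,Sogge,Wisewell}. The main work is to show that nothing worse can happen. For this we count the tubes meeting two given tubes, an idea found in Schlag's proof \cite{Schlag} of Bourgain's $\frac73$ bound and in Katz's form of the hairbrush argument \cite{Wisewell}. The new point is that when these two-parameter families are thin, the Levi-Civita connection also limits the number of pairs of tubes that can occur.

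The paper is organized as follows. Section 2 contains the test functions and a reduction used in all dimensions. Theorem \ref{three} is proved in Section 3. The two parts of Theorem \ref{main} are proved in Sections 4 and 5. In the last section we deduce Theorem \ref{generic} and Corollary \ref{dim}.

\section{Test Functions and a Reduction}

We put $b=p/q=(p-1)/n\le1$ and write $N_\theta$ for $\theta$-neighborhoods. All our counterexamples come from the next lemma.

\begin{lemma}\label{test}
Assume \eqref{N}. Let $\mathcal B$ be a set of normal Jacobi fields of bounded $C^1$ norm along a geodesic $\gamma:[0,\beta/2]\to M$, and let $\mathcal B_\theta(t)=N_\theta\{J(t):J\in\mathcal B\}\subset\R^n$. For any subinterval $I$ of length $r$ and any $0<\theta\le1$,
\[r^p\theta^{d-p}\Big(\int_0^{\beta/2}|\mathcal B_\theta(t)|\,dt\Big)^b\lesssim_\eps\theta^{-\eps}\int_I|\mathcal B_\theta(t)|\,dt.\]
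\end{lemma}

\begin{proof}
We may assume that $\theta$ is small. Use Fermi coordinates $(t,x)$ about $\gamma$. If $J\in\mathcal B$ and $|x-\theta J(t_0)|\le\theta^2$, the geodesic through $(t_0,x)$ with slope $\theta J'(t_0)$ stays within $O(\theta^2)$ of the graph of $\theta J$. Take $\delta=\theta^2$, and let $f$ be the indicator of $\{t\in I,\ x\in\theta\mathcal B_{C\theta}(t)\}$. Then $f^{**}_\delta\gtrsim r$ on $\{x\in\theta\mathcal B_\theta(t)\}$. Since $|\mathcal B_{C\theta}(t)|\lesssim|\mathcal B_\theta(t)|$, the claim is the $p$th power of \eqref{N}.
\end{proof}

We turn to positive results. By the usual passage to restricted weak type, \eqref{N} follows from the case $P=p$ of
\begin{equation}\label{disc}
\mathcal Q:=\lambda^P\delta^{d-p}(\delta^d\#\mathbb T)^b\,|E|^{-1}\le C_\eps\delta^{-\eps}.
\end{equation}
Here $\mathbb T$ is a family of $\delta$-tubes whose axes pass through distinct $\delta$-separated \emph{base points}, and $|T\cap E|\ge\lambda\delta^n$ for $T\in\mathbb T$. An exponent $P>p$ is needed only for Corollary \ref{dim}. Since $\beta$ is small, after a finite decomposition and a constant change of $\delta$ we may assume that the axes are graphs $x=X(t)$ in one chart, with $|X'|\le1$, and that $T=\{|x-X(t)|\le\delta\}$.

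Fix $0<\eps<\frac12$. A \emph{piece} with parameters $r,\rho\le\delta^\eps$, $r\rho\ge\delta$, consists of
\begin{itemize}
\item a time interval $I$ of length $r$;
\item a subfamily of $\mathbb T$ whose positions and slopes at the left endpoint $t_I$ of $I$ differ pairwise by at most $\rho r$ and $\rho$, respectively;
\item sets $Y(T)\subset T$ lying over $I$, all of the same measure.
\end{itemize}
Its ratio $\mathcal Q$ is defined as in \eqref{disc}, with $|Y(T)|=\lambda\delta^n$ and $E=\bigcup Y(T)$.

We normalize a piece by choosing one of its axes $X_*$ and applying the map
\[(t,x)\mapsto\Big(\frac{t-t_I}r,\frac{x-X_*(t)}{\rho r}\Big).\]
The tubes now have width $\sigma=\delta/(\rho r)$. We redefine $\lambda$ by $|Y(T)|=\lambda\sigma^n$, give every tube the mass $\nu(T)=\delta^d\rho^{-n}$, and let $\tau$ be the total mass. In these variables
\begin{equation}\label{Q}
\mathcal Q=r^{P-p}\lambda^P\sigma^{d-p}\tau^b\,|E|^{-1}.
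\end{equation}

The normalized axes are geodesics of the transformed Levi-Civita connection. After subtracting $X_*$, the line $x=0$ is a geodesic, so $\Gamma^i_{00}(t,0)=0$ for $i\ge1$. Hence, after scaling,
\begin{equation}\label{Gamma}
|\partial^\alpha\Gamma|\lesssim_\alpha r^{|\alpha|+1}\quad\text{on bounded sets.}
\end{equation}
Write $X(u,t)$ for the geodesic with position and slope $u=(w,v)$ at $t=0$, and $u_T$ for the parameter of $T$. Then $X(u,t)=w+tv+O(r)$ in every $C^N$ norm. In particular, over $0\le t\le1$,
\begin{equation}\label{cap}
|T\cap T'|\lesssim\sigma^d/(\sigma+|u_T-u_{T'}|).
\end{equation}

For an original time $t_0$ within $C\beta$ of $I$, let $B_{t_0}(u)$ be $\rho^{-1}$ times the difference at time $t_0$, in the original coordinates, between the geodesic $u$ and $X_*$. These maps have bounded derivatives, and $|\partial_wB_{t_0}|\lesssim r$. Slicing the disjoint balls about the base points, we find that every subfamily $\mathcal F$ satisfies
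\begin{equation}\label{mass}
\nu(\mathcal F)\lesssim\sup_{t_0}\big|N_{C\sigma}\{B_{t_0}(u_T):T\in\mathcal F\}\big|.
\end{equation}
So a parameter ball of radius $\varrho\ge\sigma$ has mass $O(\varrho^n)$, and $\tau\lesssim1$. As $|E|\ge\lambda\sigma^n$, we also have $\mathcal Q\lesssim\sigma^{1-p}$. Thus only pieces with small $\sigma$ matter.

Choose $T$ uniformly at random, then $y$ uniformly in $Y(T)$, and let $\sP$ be the law of $y$. Given $y$, the tube is uniform among those with $y\in Y(T)$. Put $\mu=\sum\nu(T)\chi_{Y(T)}$ and $\bar\mu=\tau\lambda\sigma^n/|E|$. Then $\sP$ has density $\mu/(\tau\lambda\sigma^n)$, and $\sP\{\mu\le s\bar\mu\}\le s$.

The next lemma combines the two-ends reduction of \cite{Wolff} with a broad--narrow reduction as in \cite{BG}.

\begin{lemma}\label{reduce}
Given $\eps,\eta>0$ there is $\vartheta>0$ with the following property. The ratio in \eqref{disc} is at most $C\delta^{-C\eps}$ times that of a normalized piece which, if $\sigma\le\vartheta$, satisfies:
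\begin{enumerate}
\item[(a)] at most a fraction $\eta$ of any $Y(T)$ lies over a time interval of length $\vartheta$;
\item[(b)] there is a set $E_0$ with $\sP(E_0)\ge1-\eta$ such that, for $y\in E_0$, any ball of radius $\vartheta$ contains the slopes at $y$ of at most a fraction $\eta$ of the tubes with $y\in Y(T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Pigeonholing gives a piece with $r=\rho=\delta^\eps$, at the cost of a factor $\delta^{C\eps}$. Choose a piece for which $(r\rho)^{-\eps}\mathcal Q$ is at least half of its supremum. Take $1/\vartheta$ to be an integer, and assume $\sigma\le\vartheta$.

Suppose that a fraction $\eta'$ of the tubes have subsets $Y'(T)\subset Y(T)$ of relative measure $\eta'$, and that one of the following holds. Either each $Y'(T)$ lies over one of the $1/\vartheta$ equal parts of $I$, or at each point the normalized slopes of the tubes whose $Y'(T)$ contain it lie in a ball of radius $\vartheta$. Grouping by interval, position and slope produces pieces with parameters $(\vartheta r,\rho)$ in the first case and $(r,\vartheta\rho)$ in the second. Their sets $E$ have bounded overlap, independently of $\vartheta$. Since $b\le1$, for one of them $(r\rho)^{-\eps}\mathcal Q$ has been multiplied by at least $c\eta'^{P+1}\vartheta^{-\eps}$. For $\eta'=\eta^2/2$ and small $\vartheta$ this factor exceeds $4$, which is impossible.

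By the first case, at least half of the tubes satisfy (a). Discard the others, so that $(r\rho)^{-\eps}\mathcal Q$ is still at least a quarter of the supremum. If (b) failed, we could keep at each offending point only the tubes with slopes in a popular ball. This retains a fraction $\eta^2$ of $\sum|Y(T)|$ and leads to the second case.
\end{proof}

\section{Sharp Nikodym Bounds in Dimension 3}

In this section $d=3$. For two normal Jacobi fields put $D=J_1\wedge J_2$ and $W=J_1'\wedge J_2'$. The Jacobi equation gives
\begin{equation}\label{DW}
D''=2W-(\operatorname{tr}R)D.
\end{equation}
In the setting of Definition \ref{defm} we have $|J_i'|\lesssim1$ and $|W'|\lesssim r$ on $I$, so \eqref{DW} gives $|W|\lesssim\kappa+r^2$ there. Expressing $J_1,J_2$ through their Cauchy data at a point of $I$, we get
\begin{equation}\label{easy}
\sup|D|\lesssim r+\kappa.
\end{equation}

\begin{lemma}\label{jac}
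We have $p(g)\le2+\frac1{2m(g)-3}$. If the curvature is not constant, then $m(g)\ge3$. If $g$ is not exceptional, then $m(g)=\omega$ and
\begin{equation}\label{remez}
\sup|D|\lesssim r^{2-\omega}\kappa.
\end{equation}
\end{lemma}

\begin{proof}
Assume \eqref{N} with $p=2+\frac1{2m-3}$. We prove \eqref{H} for every larger $m$. By \eqref{easy} we may assume $\kappa<r$. Apply Lemma \ref{test} with $\mathcal B=\{a_1J_1+a_2J_2:|a_i|\le1\}$ and $\theta=r\kappa'$, where $\kappa<\kappa'\le r$. We have $|\mathcal B_\theta|\ge|D|$ everywhere and $|\mathcal B_\theta|\lesssim r^2\kappa'$ on $I$. Hence $(\int|D|)^b\lesssim\kappa'^{\,p-2-2\eps}$. Now $(p-2)/b=\frac1{m-1}$, and $\sup|D|\lesssim_\eps(\int|D|)^{1-\eps}$ because all derivatives of $D$ are bounded. Letting $\kappa'\to\kappa$ proves the first claim.

Suppose that $R_{12}(t)=ct^j+\cdots$ with $c\ne0$. Let $J_1,J_2$ have Cauchy data $(e_1,0)$ and $(0,e_1)$. Solving for their second components gives
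\[D=\frac{2c\,t^{j+3}}{(j+1)(j+2)(j+3)}+\cdots.\]
Testing \eqref{H} on fixed multiples of $rJ_1$ and $J_2$, with $I=[0,r]$, gives $m(g)\ge j+3$. If the curvature is not constant, Schur's lemma shows that some $R(0)$ is not scalar. Then $j=0$ occurs.

Conversely, let $J_1,J_2$ be independent, with $D$ vanishing to order at least three at $0$. Then $D=D'=W=0$ there. Changing basis so that $J_2(0)=0$, we see that all the Cauchy data are parallel to $J_2'(0)$. So the pair spans a plane of the kind just considered. If $g$ is not exceptional, compactness shows that $\omega$ is finite and that $\sum_{i\le\omega}|D^{(i)}|\gtrsim1$ for pairs with orthonormal Cauchy data. Taylor's theorem gives \eqref{remez}. Together with \eqref{easy}, this gives \eqref{H} with $m=\omega$.
\end{proof}

For $S^2\times S^1$ we have $R=\operatorname{diag}(c^2,0)$ with $c\in[0,1]$ constant along each geodesic. Thus $(\partial_t^2+c^2)^2D=0$, and so $\sup|D|\lesssim r^{-3}\sup_I|D|=\kappa/r$. By \eqref{easy}, $m(g)=3$.

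We now prove the lower bound for $p(g)$. Consider a normalized piece. For a derivative $\partial$ in $u$ along a bounded vector, $\partial B_{t_0}$ is, as a function of $t_0$, a Jacobi field modulo the tangent direction. Over $I$ it equals $r\partial X$. So if $\beta$ is small, \eqref{H} gives
\begin{equation}\label{Hn}
|\partial_1B_{t_0}\wedge\partial_2B_{t_0}|\lesssim A\Big(\sup_{0\le t\le1}|\partial_1X\wedge\partial_2X|\Big)^{\frac1{m-1}}
\end{equation}
with $A=1$. In the rest of this section, constants may depend on $\eps,\eta,\vartheta$, the numbers $\delta$ and $\sigma$ are small, and $\lessapprox$ allows a factor $\delta^{-C\eps}$ with $C$ independent of $\eps$.

\begin{proposition}\label{core}
Assume \eqref{Hn} with $m\ge3$ and $A\ge1$. If $\eta$ is small enough in terms of $\eps$, a piece satisfying (a) and (b) of Lemma \ref{reduce} obeys
\[|E|\gtrsim\lambda^2\sigma,\qquad|E|^m\gtrapprox A^{1-m}\lambda^{2m}(\sigma\tau)^{m-1}.\]
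\end{proposition}

This implies Theorem \ref{three}. Indeed, let $m>m(g)\ge3$ and $P=p=2+\frac1{2m-3}$, so that $b=\frac{m-1}{2m-3}$. Multiply the second bound by the $(m-3)$th power of the first and take the $(2m-3)$th root. We get $|E|\gtrapprox\lambda^2\sigma^{3-p}\tau^b$, and \eqref{disc} follows from \eqref{Q} and Lemma \ref{reduce}. The case $m(g)=\infty$ is covered by Theorem \ref{MS}.

We need some preliminaries. The first is a form of Yomdin's quantitative Sard theorem \cite{YC}.

\begin{lemma}\label{sard}
Let $\Phi$ map a cube of side $\varrho\lesssim1$ in $\R^l$, $2\le l\le4$, to $\R^2$, with bounded derivatives of every order.
\begin{enumerate}
\item[(a)] If $\delta\le\theta\lesssim\varrho$, then $|N_\theta\Phi(\{|\Lambda^2d\Phi|\le a\})|\lessapprox\varrho^2a+\varrho\theta$.
\item[(b)] If $l=2$ and $\kappa\ge\sigma$, any set $\{|\Phi-x|\lesssim\sigma,\ |\det d\Phi|\ge\kappa\}$ is covered by $\lessapprox1$ discs of radius $\sigma/\kappa$.
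\end{enumerate}
\end{lemma}

\begin{proof}
In (a), rescale so that $\varrho=1$. On cubes of side $\delta^\eps$, the map $\Phi$ is within $O(\delta^2)$ in $C^1$ of a polynomial of degree $O(1/\eps)$. So we may assume that $\Phi$ is such a polynomial. All sets below are then semialgebraic of bounded complexity, and we use their standard properties \cite{YC}.

For (a), the image $S$ is the bijective image of a semialgebraic subset of dimension at most two, which has bounded area by Crofton's formula. So $|S|\lesssim a$. The boundary of $S$ has bounded length and boundedly many components, so $|N_\theta S|\lesssim a+\theta$.

For (b), the set has boundedly many components. Two points of one component are joined in it by a path of bounded complexity. Along the path each coordinate of $\Phi$ has boundedly many intervals of monotonicity, so the image has length $O(\sigma)$ counted with multiplicity. Since $|d\Phi(e)|\gtrsim\kappa|e|$, the path has length $O(\sigma/\kappa)$.
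\end{proof}

Let $\cR$ be the curvature tensor of the normalized connection. Let $F(t)$ be either $\partial_1X\wedge\partial_2X$ or a component of $\cR$ in a parallel frame along a geodesic. By \eqref{Gamma}, $F^{(j)}=O(r^{j-2})$. As $r\le\delta^\eps$, the function $F$ is within $O(\delta^2)$ in $C^3[0,1]$ of a polynomial of degree $N=N(\eps)$. Such a polynomial is comparable to its supremum outside $N$ intervals of length $\vartheta$. Taking $\eta\le\frac1{4N}$, we obtain
\begin{equation}\label{poly}
\|F\|_{C^3}\lesssim\sigma+\sup|F|\lesssim\sigma+|F(t)|\quad\text{on three quarters of every }Y(T).
\end{equation}

A \emph{contact} of $T$ is a pair $(y,T')$ with $y\in Y(T)\cap Y(T')$. It is \emph{transversal} if the two slopes at the time of $y$ differ by at least $\vartheta$. A \emph{triple} consists of $T$ and two contacts $(y_0,T_0)$, $(y_1,T_1)$, at times $s_0,s_1$. It is transversal if both contacts are, and $|s_0-s_1|\ge\vartheta$.

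Let $\Psi(s_0,s_1)$ be the parameter of the geodesic meeting the axis of $T_i$ at time $s_i$, for $i=0,1$. This map has bounded derivatives for $|s_0-s_1|\ge\vartheta/2$. For a transversal triple, $u_T=\Psi(s_0,s_1)+O(\sigma)$. Put $J_i=\partial_{s_i}X(\Psi,t)$, and define the \emph{thickness} of the triple as $\sigma+\sup_{[0,1]}|J_0\wedge J_1|$.

A \emph{flag} is a geodesic $\gamma$ with a parallel covector field $\phi$, $|\phi|\approx1$, that annihilates $\dot\gamma$. We call it \emph{$\kappa$-flat} if $|\phi(\cR(e,\dot\gamma)\dot\gamma)|\lesssim\kappa$ for $0\le t\le1$ and all unit $e\in\ker\phi$. We call it \emph{fully $\kappa$-flat} if $|\phi(\cR(e,e')e'')|\lesssim\kappa$ for all unit $e,e',e''\in\ker\phi$.

\begin{lemma}\label{flat}
Take a transversal triple of thickness at most $\kappa$. Let $\phi$ be the flag along the axis of $T$ that annihilates the direction of $T_1$ at time $s_1$. Then $\phi$ is $\kappa$-flat, and at time $s_0$ it annihilates the direction of $T_0$ up to $O(\kappa)$.
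\end{lemma}

\begin{proof}
Since $\sigma\le\kappa$, we may replace the axis by the geodesic $\gamma$ with parameter $\Psi(s_0,s_1)$. Use an affine parameter and a parallel frame of the tangent bundle modulo $\dot\gamma$. Then $J_i''=-RJ_i$ with $R=\cR(\cdot,\dot\gamma)\dot\gamma$. Moreover $J_0(s_1)=J_1(s_0)=0$, and $J_i(s_i)=\xi_i$ is the direction of $T_i$ modulo $\dot\gamma$. The vectors $\xi_0,\xi_1,J_0'(s_1),J_1'(s_0)$ all have length $\approx1$.

Put $D=J_0\wedge J_1$ and $W=J_0'\wedge J_1'$. By \eqref{poly} and \eqref{DW}, the functions $D,D',W,W'$ are $O(\kappa)$. Consider the tensor
\[S=J_0\otimes J_1'-J_1\otimes J_0'.\]
Its antisymmetric part is given by $D'$, and the Jacobi equation gives $|S'|\lesssim|W|+|D|\lesssim\kappa$. Since $S(s_1)=-\xi_1\otimes J_0'(s_1)$, it follows that $S=c\,\xi_1\otimes\xi_1+O(\kappa)$ along all of $\gamma$, with $|c|\approx1$. Comparing with $S(s_0)=\xi_0\otimes J_1'(s_0)$ gives $\xi_0\wedge\xi_1=O(\kappa)$. Finally,
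\[-W'=RJ_0\wedge J_1'-RJ_1\wedge J_0'=c\,R\xi_1\wedge\xi_1+O(\kappa),\]
so $R\xi_1\wedge\xi_1=O(\kappa)$. These are the two claims.
\end{proof}

\begin{proof}[Proof of Proposition \ref{core}]
Choose $T$ uniformly. Choose two contacts independently, each by taking $y$ uniformly in $Y(T)$ and then $T'$ uniformly among the tubes with $y\in Y(T')$. The law of $(T,y,T')$ is symmetric in $T$ and $T'$. By (a) and (b), the triple fails to be transversal with probability at most $6\eta$.

\smallskip
\emph{Step 1: choice of the thickness.} Let $C_0$ bound all thicknesses, and put $\kappa_j=C_0\delta^{j\eps}$ for $0\le j\le j_*=\ceil{2/\eps}$. Let $\pi_j$ be the probability that the triple is not transversal or has thickness greater than $\kappa_j$. Then $\pi_0\le6\eta$ and $\pi_{j_*}=1$. If $\eta\le100^{-j_*-1}$, there is $j$ with
\[\pi_{j+1}\ge100\pi,\qquad\text{where }\pi=\max(\pi_j,\eta).\]
Put $\kappa=\kappa_j$ and $a=A\kappa^{1/(m-1)}\gtrsim\kappa$. With probability at least $99\pi$, the triple is transversal and has thickness in $(\delta^\eps\kappa,\kappa]$. In particular $\kappa\ge\sigma$.

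\smallskip
\emph{Step 2: matching flags.} For each $T$ fix a second contact for which the conditional probability of a nontransversal triple, or of thickness greater than $\kappa$, is at most its average given $T$. Let $\phi_T$ be the flag it defines in Lemma \ref{flat}, or any flag if this contact is not transversal. Say that $T$ \emph{accepts} a contact if, together with the fixed one, it forms a transversal triple of thickness at most $\kappa$. Call $(y,T')$ \emph{matched} if $T$ accepts $(y,T')$ and $T'$ accepts $(y,T)$. By symmetry, a contact is unmatched with probability at most $2\pi$. Call $T$ \emph{good} if, given $T$, a contact is matched with probability at least $\frac12$. Then $T$ fails to be good with probability at most $4\pi$.

At a matched contact both flags are $\kappa$-flat. Both annihilate the two transversal directions $e,e'$ of $T,T'$ up to $O(\kappa)$. So they agree there up to a scalar and an error $O(\kappa)$. Consequently $\phi_T(\cR(e',e)e)$ and $\phi_T(\cR(e,e')e')$ are $O(\kappa)$. By linearity and antisymmetry, $\phi_T$ is fully $\kappa$-flat at that time. For good $T$ this happens on half of $Y(T)$, so by \eqref{poly} the flag $\phi_T$ is fully $\kappa$-flat for all $0\le t\le1$.

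Let $\mathcal G$ be the event that the triple is transversal with thickness in $(\delta^\eps\kappa,\kappa]$, both contacts are matched, $T$ is good, and $\mu(y_0),\mu(y_1)\ge\eta\bar\mu$. Its probability is at least $(99-4-4-2)\pi\ge\eta$.

\smallskip
\emph{Step 3: for fixed $T_0$, the tubes $T_1$ that occur in $\mathcal G$ have mass $\lessapprox a$.} The argument is a quantitative version of Cartan's criterion for totally geodesic submanifolds. A flag can be \emph{turned} at time $s$ by an amount $\alpha$, as follows. Add $\alpha\phi_x^\perp$ to the slope, where $\phi_x^\perp$ is the spatial part of $\phi(s)$ rotated by a right angle. Then transport $\phi(s)$ along the new geodesic.

Starting from the flag of $T_0$ and turning twice by bounded amounts, we get a smooth family of geodesics $\Theta(z)$, with $z$ in a bounded box in $\R^4$. By Step 2, each $T_1$ in question satisfies $u_{T_1}=\Theta(z)+O(\kappa)$ for some $z$ such that the first new flag is fully $\kappa$-flat and the second is $\kappa$-flat.

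Fix such a $z$ and vary one of its coordinates. Along each of the two new geodesics, let $J$ be the variation field and $\zeta$ the covariant derivative of $\phi$ with respect to that coordinate. We have $\phi(\dot\gamma)=0$, $\phi$ is parallel, and the connection is torsion free. So for parallel $e\in\ker\phi$,
\begin{equation}\label{hol}
\phi(J)'=-\zeta(\dot\gamma),\qquad\zeta(e)'=-\phi(\cR(\dot\gamma,J)e).
\end{equation}
Moving the point of evaluation along a geodesic adds a multiple of $\dot\gamma$ to $J$ and nothing to $\zeta$. Hence the pair $(\phi(J),\zeta|_{\ker\phi})$ does not jump at a turn. It vanishes at the first turn, since the flag of $T_0$ is fixed.

Along the first geodesic, the second expression in \eqref{hol} is $O(\kappa+|\phi(J)|)$ by full flatness. Gronwall's inequality shows that the pair is $O(\kappa)$ at the second turn. Along the second geodesic we use \eqref{hol} with $e=\dot\gamma$ only, and get $\phi(J)=O(\kappa)$ for $0\le t\le1$.

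Thus, at each time, all $z$-derivatives of $X(\Theta(z),t)$ lie within $O(\kappa)$ of one line, and their wedge products are $O(\kappa)$. By \eqref{Hn}, $|\Lambda^2d(B_{t_0}\circ\Theta)|\lesssim a$ at $z$. Lemma \ref{sard}(a) with $\theta=C\kappa$ and \eqref{mass} give the claim.

\smallskip
\emph{Step 4: for fixed $T_0,T_1$, the family $\mathcal F$ of tubes $T$ that occur in $\mathcal G$ satisfies}
\begin{equation}\label{mid}
\nu(\mathcal F)\lessapprox\min\Big(a,\ \frac{a|E|}{\lambda^2\kappa}\Big).
\end{equation}
For each $T\in\mathcal F$ choose one such triple, with contact times $z_T=(s_0,s_1)$. By \eqref{Hn}, \eqref{mass} and Lemma \ref{sard}(a) for $B_{t_0}\circ\Psi$, the tubes with $z_T$ in a square of side $\varrho\ge\sigma$ have mass
\begin{equation}\label{loc}
\lessapprox\varrho^2a+\varrho\sigma.
\end{equation}
The case $\varrho=1$ is the first bound in \eqref{mid}.

For the second, group the tubes according to the square of side $\sigma/\kappa$ that contains $z_T$. By \eqref{poly}, there is a subset $Y'(T)\subset Y(T)$, of at least half its measure, on which $\sigma+|J_0\wedge J_1|\gtrsim\delta^\eps\kappa$. We claim that each point $(t,x)$ lies in sets $Y'(T)$ from $\lessapprox1$ groups. If $\kappa\le C\delta^{-\eps}\sigma$, there are only $\lessapprox1$ groups. Otherwise apply Lemma \ref{sard}(b) to $X(\Psi(\cdot),t)$.

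Within a group we use C\'ordoba's $L^2$ argument \cite{Cordoba}. Transversality gives $|z_T-z_{T'}|\lesssim\sigma+|u_T-u_{T'}|$. So by \eqref{cap} and \eqref{loc}, summing over dyadic $\varrho$,
\[\int\Big(\sum_{T\in\mathcal F}\nu(T)\chi_{Y'(T)}\Big)^2\lessapprox\nu(\mathcal F)\sum_{\sigma\le\varrho\lesssim\sigma/\kappa}(\varrho^2a+\varrho\sigma)\frac{\sigma^3}\varrho\lessapprox\nu(\mathcal F)\frac{\sigma^4a}\kappa.\]
By Cauchy--Schwarz, the left side is $\gtrsim(\nu(\mathcal F)\lambda\sigma^2)^2/|E|$. This proves \eqref{mid}.

\smallskip
\emph{Step 5: counting.} Put $h=\lambda\bar\mu/\sigma=\tau\lambda^2\sigma/|E|$. Given $T$, the probability of a transversal contact with a specified $T'$, at a point where $\mu\ge\eta\bar\mu$, is
\[\lesssim\frac{\sigma^3}{\lambda\sigma^2}\cdot\frac{\nu(T')}{\bar\mu}=\frac{\nu(T')}h.\]
Summing over $T'$ and averaging over $T$ gives $h\lesssim\tau$, that is, $|E|\gtrsim\lambda^2\sigma$.

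Likewise, a specified $(T_0,T,T_1)$ contributes $\lesssim\nu(T_0)\nu(T)\nu(T_1)/(\tau h^2)$ to the probability of $\mathcal G$. Sum over $T$ by Step 4, over $T_1$ by Step 3, and then over $T_0$. We obtain
\[h\lessapprox a,\qquad h^2\lessapprox\frac{a^2|E|}{\lambda^2\kappa}.\]
As $m\ge3$, this gives $h^{m-1}\lessapprox a^{m-1}|E|/(\lambda^2\kappa)=A^{m-1}|E|/\lambda^2$. This is the second bound of the proposition.
\end{proof}

\section{Instability of Nikodym Bounds in Dimension $d$}

We first recall that the Jacobi operator along one geodesic can be changed at will. Take Fermi coordinates about a short geodesic segment. Let $S(t)$ be a small symmetric matrix function with compact support, and let $\chi$ be a cutoff equal to one near $x=0$. Put
\begin{equation}\label{pert}
g_S=g-\chi(x)\langle S(t)x,x\rangle\,dt^2.
\end{equation}
The metrics $g_S$ and $g$ agree to first order on the axis. So the axis is still a unit speed geodesic with the same parallel frame. Linearizing the geodesic equation shows that $R$ is replaced by $R+S$.

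For a subspace $K\subset\R^n$, let $V_K$ be the space of Jacobi fields with $J(0),J'(0)\in K$. Write $\ev_tJ=J(t)$.

\begin{lemma}\label{sub}
Let $\dim K=k$ with $1\le k\le n/2$, and let $K$ be invariant under $R^{(i)}(0)$ for $i<j$. Suppose that $\ev_t$ is injective on $V_K$ for some arbitrarily small $t>0$. Then \eqref{N} implies
\[b\,\big(2k(j+3)-n-k\big)\le k(j+2).\]
\end{lemma}

\begin{proof}
Let $\mathcal B=\{J\in V_K:|J(0)|\le r,\ |J'(0)|\le1\}$, $I=[0,r]$ and $\theta=r^{j+3}$. On $I$, the $K$ component of $J\in\mathcal B$ is $O(r)$. The block of $R$ from $K$ to $K^\perp$ is $O(r^j)$ there, so the $K^\perp$ component is $O(\theta)$. Thus $|\mathcal B_\theta|\lesssim r^k\theta^{n-k}$ on $I$. On a fixed interval where $\ev_t$ is injective, $|\mathcal B_\theta|\gtrsim r^k\theta^{n-2k}$. Lemma \ref{test} gives
\[r^p\theta^{d-p}(r^k\theta^{n-2k})^b\lesssim\theta^{-\eps}r^{k+1}\theta^{n-k}.\]
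Substitute $p=1+nb$ and let $r\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Since $R$ is symmetric, we may replace $K$ by $K^\perp$ and assume $k=\dim K\le n/2$. Fix a small $t_*>0$, and let $\mathcal S$ be the Fr\'echet space of smooth symmetric $S$ supported in $[0,t_*]$. For $0<t<t_*$, let $U_t\subset\mathcal S$ be the open set of those $S$ for which $\ev_t$ is injective on the space $V_K$ of the equation $J''+(R+S)J=0$.

The set $U_t$ is nonempty. To see this, take an injective map $L:K\to K^\perp$, extended by zero, and the constant matrix $\varepsilon(L+L^T)$ in place of $R+S$. The solution with data $y_0,y_1\in K$ has $K$ and $K^\perp$ components
\[y_0+ty_1+O(\varepsilon^2),\qquad-\varepsilon L\Big(\frac{t^2}2y_0+\frac{t^3}6y_1\Big)+O(\varepsilon^2).\]
These determine $y_0,y_1$ when $\varepsilon$ is small. Now choose $S$ so that $R+S$ is close to this constant matrix in $L^1[0,t]$.

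The Gram determinant of $\ev_t|_{V_K}$ is real analytic on every line in $\mathcal S$, so $U_t$ is dense. By Baire's theorem there are arbitrarily small $S$ in $\bigcap_{i\ge2}U_{t_*/i}$. As $S$ vanishes to infinite order at $0$, Lemma \ref{sub} applies to $g_S$ with every $j$. Letting $j\to\infty$ gives $b\le\frac12$, that is, $p(g_S)\le\frac{d+1}2$. Theorem \ref{MS} gives equality.
\end{proof}

\section{Stability of Nikodym Bounds in Dimension $d$}

We now prove Theorem \ref{main}(ii). The hypothesis enters through the following lemma.

\begin{lemma}\label{formal}
Let $g$ be nonexceptional. There is $c_0>0$ such that the following holds uniformly for metrics near $g$. If $1\le k<n$, and $V$ is a $2k$-dimensional space of normal Jacobi fields along a short geodesic, normed by Cauchy data, then
\[\big|\{t:|\Lambda^{k+1}(\ev_t|_V)|\le\theta\}\big|\lesssim\theta^{c_0}.\]
\end{lemma}

\begin{proof}
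By compactness and the standard sublevel set estimate, it suffices to show that, for $g$ itself, $\Lambda^{k+1}(\ev_t|_V)$ cannot vanish to infinite order at $t=0$. Suppose that it does. Let $\mathbf J$ be the $n\times2k$ matrix of Taylor series of a basis of $V$. Over the field of formal Laurent series, its image $\mathcal K$ has dimension at most $k$, and its kernel $\mathcal K_0$ has dimension at least $k$.

For $c\in\mathcal K_0$ we have $\mathbf J'c=-\mathbf Jc'\in\mathcal K$. The map $c\mapsto\mathbf J'c$ is injective on $\mathcal K_0$, because the Cauchy data of the basis are independent. So $\dim\mathcal K=k$ and $\mathbf J'\mathcal K_0=\mathcal K$. Also $\mathbf J''c=-R\mathbf Jc=0$ and $(\mathbf Jc)''=0$, whence
\[(\mathbf J'c)'=\mathbf J'c'=-\tfrac12\mathbf Jc''\in\mathcal K.\]
Thus $\mathcal K$ is closed under differentiation. Its reduced echelon basis is therefore constant, and spans a subspace $K\subset\R^n$. Since $R\mathbf J=-\mathbf J''$, every Taylor coefficient of $R$ preserves $K$. This is a contradiction.
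\end{proof}

We shall also use the multilinear Kakeya inequality of Bennett, Carbery and Tao, in the form given by Guth \cite[Theorem 7]{Guth}. For every $\eps>0$ there is $c>0$ with the following property. If $\mathbb T_l$, $1\le l\le d$, is a family of $\sigma$-neighborhoods of $c$-Lipschitz graphs over the $l$th axis, then
\begin{equation}\label{ML}
\int_{[0,1]^d}\prod_l\Big(\sum_{T\in\mathbb T_l}\chi_T\Big)^{1/n}\lesssim_\eps\sigma^{d-\eps}\prod_l(\#\mathbb T_l)^{1/n}.
\end{equation}

Suppose that Theorem \ref{main}(ii) fails. Then there are $g_i\to g$ and $p_i\to\frac{d+1}2$ with $p_i>p(g_i)$. Fix a small $\beta$. For each $i$, the bound \eqref{disc} with $P=p=p_i$ fails by a power of $\delta$. Apply Lemma \ref{reduce} with $\eta=\frac1{10}$, first choosing $\eps$ and then $\delta$ small. Since $\mathcal Q\lesssim\sigma^{1-p}$, we get a piece satisfying (a) and (b) with
\[\mathcal Q\ge1,\qquad r,\rho,\sigma\le1/i,\qquad\vartheta\ge\sigma^{1/i}.\]
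The bounds \eqref{Gamma}--\eqref{mass} are uniform in $i$.

We suppress the index $i$. A sequence is \emph{negligible} if it is $O(\sigma^c)$ for some fixed $c>0$, and \emph{substantial} if it is at least $\sigma^{o(1)}$. A nonnegative sequence that is not negligible is substantial along a subsequence. In this section $\lessapprox$ and $\approx$ allow factors $\sigma^{o(1)}$.

\smallskip
\emph{Step 1: many pairs of points are joined by a tube.} Let $x,y$ be independent uniform points of $Y(T)$, with times $t_x,t_y$. Their joint density is $\mu(x,y)/(\tau\lambda^2\sigma^{2n})$, where $\mu(x,y)$ is the mass of the tubes with $x,y\in Y(T)$. By \eqref{mass}, $\mu(x,y)\lesssim(\sigma/|t_x-t_y|)^n$. Hence (a) gives the bush bound $|E|\gtrapprox\lambda\sigma^{n/2}\tau^{1/2}$. On the other hand, $\mathcal Q\ge1$ gives $|E|\lessapprox\lambda^p\sigma^{n/2}\tau^{1/2}$. Therefore
\begin{equation}\label{bush}
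\lambda\approx1,\qquad|E|^2\approx\tau\sigma^n.
\end{equation}

For substantial $s$, let $G_s$ be the set of pairs with
\[|t_x-t_y|\ge cs\lambda,\qquad\mu(x),\mu(y)\ge s\bar\mu,\qquad\mu(x,y)\ge s\tau\lambda^2\sigma^{2n}/|E|^2.\]
It has probability at least $1-4s$. On it $\mu(x,y)\approx\sigma^n$, and the density of the joint law with respect to $\sP\times\sP$ is $\tau\mu(x,y)/(\mu(x)\mu(y))\lessapprox1$. Consequently:
\begin{enumerate}
\item[(A)] The pairs $(x,y)$ that occur in an event of substantial probability form a set of substantial $\sP\times\sP$ measure.
\end{enumerate}

\smallskip
\emph{Step 2: the dimension of $E$.} A \emph{$j$-sheet} is the image $\exp_y\Pi$ of a ball of large fixed radius in a $j$-dimensional subspace $\Pi$. By \eqref{Gamma}, sheets are $C^2$-close to affine discs.

If $F$ is bounded in $C^2[0,1]$, the set $\{|F|\le\theta,\ |F'|\ge\theta^{1/4}\}$ has measure $O(\theta^{1/2})$. Indeed, on each interval of length $c\theta^{1/4}$ that meets it, it occupies length $O(\theta^{3/4})$. Applying this to the defining functions of a sheet along each axis, we get:
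\begin{enumerate}
\item[(B)] Let $Z$ be a sheet and $\theta$ negligible. Outside an event of negligible probability, if $y\in N_\theta Z$, then $T$ makes a negligible angle with $Z$ at $y$.
\end{enumerate}

Let $j\le d$ be the least positive integer such that, along some subsequence, $\sP(E_0\cap N_\theta Z)$ is substantial for some $j$-sheet $Z$ and some negligible $\theta$. Pass to that subsequence. By (B) and (b), $j\ge2$. We claim:
\begin{enumerate}
\item[(C)] Let $\Pi(y)$ be any field of subspaces of dimension less than $j$. The probability that $y\in E_0$ and the angle between $T$ and $\Pi(y)$ is below a given negligible bound is negligible.
\end{enumerate}
Otherwise this probability is substantial along a subsequence. By Cauchy--Schwarz, so is the probability that both $(T,x)$ and $(T,y)$ lie in the event. Then $x\in E_0$ is at negligible distance from $\exp_y\Pi(y)$. By (A) and Fubini's theorem, some such sheet contradicts the minimality of $j$.

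Now take $l\le j$ tubes through $y$, conditionally independent given $y$. If the wedge of their directions is negligible, one of them makes a negligible angle with the span of the previous ones. So (C) and a diagonal argument give:
\begin{enumerate}
\item[(D)] For every substantial $s$ there is a substantial $\theta\to0$ such that the probability that $y\in E_0$ and this wedge is at most $\theta$ does not exceed $s$.
\end{enumerate}

\smallskip
\emph{Step 3: $j<d$.} Suppose that $j=d$, and apply (D) with $l=d$ and $s=\frac12$. Pigeonhole $y$ into a ball of radius $\theta^2$, and the $d$ directions into caps of radius $\theta^2$ whose centers have wedge $\gtrsim\theta$. The probability remains substantial. Let $\mu_l$ be the part of $\mu$ in this ball coming from tubes with direction in the $l$th cap. Then $\int\prod_l(\mu_l/\mu)\,d\sP\gtrapprox1$. So $\mu_l\gtrapprox\mu\gtrapprox\bar\mu$ for all $l$ on a set of substantial $\sP$ measure.

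A linear map of norm $O(1/\theta)$ turns the axes, inside the ball, into $O(\theta)$-Lipschitz graphs over the coordinate axes. Thus \eqref{ML} gives
\[\bar\mu^{1/n}\tau\sigma^n\lessapprox\int\prod_l\mu_l^{1/n}\lessapprox\sigma^d\tau^{d/n}.\]
This says that $|E|\gtrapprox1$, contrary to \eqref{bush}.

\smallskip
\emph{Step 4: $r$ is substantial.} Let $G=G_{1/20}\cap(E_0\times E_0)$, which has probability at least $\frac12$. Let $k(x,y)\lessapprox1$ be the density, with respect to $\sP\times\sP$, of the joint law restricted to $G$. Choose a tube $T_0$ and independent points $z,z'\in Y(T_0)$. By Cauchy--Schwarz,
\[\mathbb E\int k(z,y)k(z',y)\,d\sP(y)\ge\Big(\iint k\,d\sP\,d\sP\Big)^2\ge\frac14.\]
The measure $k(z,y)\,d\sP(y)$ is the part, with $(z,y)\in G$, of the law of $y$ obtained by choosing a tube $T_1$ through $z$ and then $y\in Y(T_1)$. So both $(z,y)$ and $(z',y)$ lie in $G$ with substantial probability. By (D) and \eqref{bush}, we may also require the angle between $T_0,T_1$ and the separation $|t_z-t_{z'}|$ to be substantial.

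Fix $T_0,z,T_1$ for which this holds on a set $H$ of pairs $(z',y)$ with $|H|\gtrapprox\sigma^{2n}$. Let $\mathcal F$ be the family of tubes containing a pair from $H$. Such a tube makes substantial angles with $T_0$ and $T_1$, so it contains a set of pairs of measure $\lessapprox\sigma^{2d}$. As $\mu(z',y)\gtrapprox\sigma^n$ on $H$, we get
\[\nu(\mathcal F)\gtrapprox\sigma^{3n-2d}=\sigma^{n-2}.\]

On the other hand, define $\Psi(s_0,s_1)$ as in Section 3. Each $T\in\mathcal F$ has $u_T$ within $\lessapprox\sigma$ of a value $\Psi(s_0,s_1)$ with $|s_0-s_1|$ substantial. On the $\sigma^{1/2}$-square about such a point, $\Psi$ has $C^2$ norm $\lessapprox1$. The slopes of chords joining two intersecting straight lines lie on a line. Hence the slope component of $\Psi$ is within $\lessapprox r+\sigma$, in $C^1$, of a map into a line. Since $|\partial_wB_{t_0}|\lesssim r$, the second singular value of $d(B_{t_0}\circ\Psi)$ is $\lessapprox r+\sigma$.

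The image of each square therefore lies within $\lessapprox\sigma$ of a rectangle with sides $\lessapprox\sigma^{1/2}$ and $\lessapprox r\sigma^{1/2}$. We need $O(\sigma^{-1})$ squares, so \eqref{mass} gives $\nu(\mathcal F)\lessapprox\sigma^{n-2}(r+\sigma^{1/2})$. Thus $r\gtrapprox1$.

\smallskip
\emph{Step 5: conclusion.} Let $Z$ be the sheet from Step 2 and $E_1=E_0\cap N_\theta Z$. For $y\in E_1$, let $\Pi(y)$ be the tangent space of $Z$ at the nearest point, and let $Z_y=\exp_y\Pi(y)$. Consider $x,y\in Y(T)\cap E_1$. By (B), outside an event of negligible probability, $T$ makes negligible angles with $\Pi(x)$ and $\Pi(y)$. Then $x$ is at negligible distance from $Z_y$.

We claim that, outside another such event, the tangent space of $Z_y$ near $x$ is at negligible distance from $\Pi(x)$ in the Grassmannian. If not, pass to a subsequence and use (A). We find $y$ and a set of points $x\in E_1$ of substantial $\sP$ measure, at negligible distance from $Z_y$, at which the two spaces are a substantial distance apart. Apply (B) to both $Z$ and $Z_y$. Apart from negligible probability, the tubes through these points make negligible angles with both spaces. So they make a negligible angle with a $(j-1)$-dimensional subspace depending only on $x$. This contradicts (C).

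By H\"older's inequality, three independent points $y_1,y_2,x$ of $Y(T)$ all lie in $E_1$ with substantial probability. So we can fix $T,y_1,y_2$, with $|t_{y_1}-t_{y_2}|$ substantial, such that the conclusions above hold for $(x,y_1)$ and $(x,y_2)$ for a substantial fraction of the points $x\in Y(T)$.

Put $k=j-1$, so that $1\le k<n$. Let $V_l$, $l=1,2$, be the $k$-dimensional space of variations $J$ of the axis of $T$ with $J(t_{y_l})=0$ and $(0,J'(t_{y_l}))\in\Pi(y_l)$. Up to negligible errors, these come from geodesics lying in $Z_{y_l}$. So for unit $J\in V_l$, the vector $(0,J(t_x))$ is at negligible distance from the $k$-dimensional space $\Pi(x)\cap\{dt=0\}$. The angle between $V_1$ and $V_2$ is substantial, so the same holds for unit $J\in V=V_1\oplus V_2$.

Hence $|\Lambda^{k+1}(\ev_t|_V)|$ is negligible on a set of times of substantial measure. By Step 4, this remains true in the original coordinates. This contradicts Lemma \ref{formal}, and the proof of Theorem \ref{main} is complete. \qed

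\section{Generic Metrics and Nikodym-Type Sets}

\begin{proof}[Proof of Theorem \ref{generic}]
We first check that nonexceptional metrics are generic; compare \cite{LP,DGG}. Pairs consisting of a tangent direction and a $k$-dimensional normal subspace $K$ form a compact manifold of dimension $2n+1+k(n-k)$. The first $N$ Taylor coefficients of the block of $R$ from $K$ to $K^\perp$ define a section of a vector bundle of rank $Nk(n-k)$ over it.

By \eqref{pert}, the value of this section at any given point can be moved in every direction by perturbing $g$. By compactness, one finite-dimensional family of perturbations does this at all points. If the rank exceeds the dimension, Sard's theorem shows that the section has no zeros for an open dense set of metrics. Doing this for each $k$ and applying Theorem \ref{main}(ii) gives the lower bound.

For the upper bound, let $k=\lfloor n/2\rfloor$. Consider the metrics having a geodesic with the following two properties. First, $R(0)$ has simple eigenvalues. Second, if $K$ is spanned by its first $k$ eigenvectors, the block $L:K\to K^\perp$ of $R'(0)$ is injective. These metrics form an open set, which is dense by \eqref{pert}. The field in $V_K$ with data $y_0$ and $y_1/t$ has, at time $t$, the components
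\[y_0+y_1+O(t^2),\qquad-t^3L\Big(\frac{y_0}6+\frac{y_1}{12}\Big)+O(t^4).\]
So $\ev_t$ is injective on $V_K$ for small $t>0$. Lemma \ref{sub} with $j=1$ gives $b\le3k/(7k-n)$.

When $d=3$, the manifold of pairs has dimension $6$. We may take $N=7$, so generically $\omega\le9$. Also $\omega\ge5$ for every nonexceptional metric, as was shown in \cite{DGG}. Indeed, at any point the Ricci form is a multiple of the metric on some plane. In the direction normal to that plane $R(0)$ is scalar, and a frame that diagonalizes $R'(0)$ has $R_{12}=O(t^2)$. Theorem \ref{three} now gives the five listed values.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dim}]
By \eqref{remez}, the hypothesis \eqref{Hn} holds with $m=3$ and $A=r^{2-\omega}$. Proposition \ref{core} gives
\[|E|\gtrsim\delta^{C\eps}r^{2(\omega-2)/3}\lambda^2(\sigma\tau)^{2/3}.\]
By \eqref{Q} and Lemma \ref{reduce}, the bound \eqref{disc} holds with $p=\frac73$ and $P=\frac73+\frac23(\omega-2)$.

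The rest is the usual covering argument. Passing to a subset of positive outer measure, we may assume that the segments meet $\mathcal N$ in length bounded below. Cover $\mathcal N$ by small balls. For some dyadic $\delta$, the balls of radius about $\delta$ cover length $\gtrsim(\log\frac1\delta)^{-2}$ of the segments through a set of points of outer measure $\gtrsim(\log\frac1\delta)^{-2}$. Apply \eqref{disc} to the union of their dilates. It shows that there are $\gtrsim_\eps\delta^{-7/3+\eps}$ such balls. Hence $\dim_H\mathcal N\ge\frac73$.
\end{proof}

\end{document}
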